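\documentclass[12pt,oneside]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist{leftmargin=0.9cm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\add}{\mathsf{add}}
\newcommand{\st}{\mathsf{st}}
\newcommand{\Cat}{\mathsf{Cat}}
\newcommand{\Kb}{K^{b}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bA}{\bar{\mathcal{A}}}
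\newcommand{\bB}{\bar{\mathcal{B}}}
\newcommand{\bC}{\bar{\mathcal{C}}}
\newcommand{\bW}{\bar{\mathcal{W}}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Sl}{\mathfrak{sl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\SBim}{\mathrm{SBim}}
\newcommand{\Fund}{\mathrm{Fund}}
\newcommand{\proj}{\text{-}\mathrm{proj}}

\begin{document}
\title{Tensor $2$-Product for $\mathfrak{gl}_{N}$: Braiding and Duals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The program of Crane and Frenkel calls for a categorification of the representations of a quantum group that has a tensor product, a braiding and duals, all coherent up to homotopy. We construct one for $\gl_N$, for every $N$. It is a braided monoidal $(\infty,2)$-category with stable Hom categories, in which every object has a dual and every $1$-morphism has both adjoints. Its Grothendieck groups are the spaces of intertwiners between tensor products of fundamental representations. Its link invariant is Khovanov--Rozansky homology, which thereby becomes an $\infty$-local system on the space of framed links.

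The main new step is a descent theorem: a coherent braiding on complexes passes to every monoidal quotient of the underlying additive $2$-category.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

Crane and Frenkel \cite{CF} proposed to obtain invariants of $4$-manifolds by categorifying the representation theory behind the Reshetikhin--Turaev invariants. That theory uses three structures on the representations of a quantum group: tensor product, braiding and duals. The first two give invariants of braids. Cups and caps, and therefore links, need the third. In a categorification the braiding is given by chain complexes, so the three structures have to be coherent up to homotopy.

One approach begins with Kac--Moody $2$-representations. Webster \cite{Web} categorified tensor products of simple modules and the tangle operators between them. McMillan \cite{Mc1,Mc2} defined the tensor $2$-product of the fundamental $2$-representation of $\Sl_2$ with a general one, and proved that the negative half of the $2$-category also acts on the product. Manion and Rouquier \cite{MR} gave a product for the positive half of $\gl(1|1)$, and Rouquier has announced a general one. More recently, Miemietz and Torzewska \cite{MT} axiomatized additive coproducts, and Aganagic \cite{Ag} described a product obtained by gluing Fukaya categories.

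A second approach begins with the $1$-morphisms between tensor $2$-products. For products of fundamental representations of $\gl_N$, skew Howe duality describes the intertwiners by ladders \cite{CKM}. These are categorified by foams \cite{LQR,QR}, and the categorified ladders act on Webster's categories \cite{MW}. Two braided $2$-categories have come out of this work.
\begin{itemize}
\item The one of Morrison, Walker and Wedrich \cite{MWW} has duals and yields invariants of $4$-manifolds. Its $2$-morphisms are homology classes, so it has neither cones nor higher homotopies.
\item The one of Liu, Mazel-Gee, Reutter, Stroppel and Wedrich \cite{LMRSW} (see also \cite{SW}) is homotopy coherent and has stable Hom categories. It categorifies the Hecke algebras. It has no nonzero $1$-morphisms between different numbers of strands, so only its unit object has a dual.
\end{itemize}
A coherent, locally stable theory with duals is the expected input for the higher-dimensional field theories discussed in \cite{St} and \cite[\S1.1]{LMRSW}. We construct such a theory for $\gl_N$. We know of no earlier one, even for $N=2$.

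\subsection{Result}

Let $k$ be a field of characteristic zero. By a \emph{braided $2$-category} we mean an $\EE_2$-algebra in $\infty$-categories enriched in graded, $k$-linear, idempotent-complete stable $\infty$-categories (see \S\ref{sec:conv}). We write $\boxtimes$ for its product and $\one$ for its unit. Let $S$ be the ring of symmetric polynomials over $k$ in $N$ variables of degree $2$, and $S_+$ its augmentation ideal. Let $V$ be the vector representation of $U_q(\gl_N)$ over $\mathbb{Q}(q)$. For $\ba=(a_1,\dots,a_s)$ put $\Lambda^{\ba}V=\Lambda_q^{a_1}V\otimes\dots\otimes\Lambda_q^{a_s}V$.

\begin{thm*}[Main result]
For every $N\geq1$ there is a braided $2$-category $\cF_N$, with objects $\Lambda^1,\dots,\Lambda^N$, that has the following properties. Put $\Lambda^0=\one$ and $\Lambda^{\ba}=\Lambda^{a_1}\boxtimes\dots\boxtimes\Lambda^{a_s}$.
\begin{itemize}
\item The object $D=\Lambda^N$ is invertible, and every nonzero object is equivalent to some $D^{-r}\boxtimes\Lambda^{\ba}$. The braiding of $\Lambda^1$ with itself is the Rouquier complex.
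\item Every object has a dual, and the dual of $\Lambda^a$ is $\Lambda^{N-a}\boxtimes D^{-1}$. Every $1$-morphism has a left and a right adjoint.
\item There are isomorphisms, compatible with composition and tensor product,
\[
K_0\bigl(\cF_N(\Lambda^{\ba},\Lambda^{\bb})\bigr)\otimes_{\mathbb{Z}[q^{\pm1}]}\mathbb{Q}(q)\cong\Hom_{U_q(\gl_N)}(\Lambda^{\ba}V,\Lambda^{\bb}V).
\]
\item We have $\cF_N(\one,\one)=\Kb(S\proj)$. Every nonzero Hom category consists of the bounded complexes over an additive category whose morphism spaces are free of finite rank over $S$. Modulo $S_+$, that additive category is the category of projective modules over a cyclotomic quiver Hecke algebra.
\item The object $\Lambda^1$ determines an $\infty$-local system of complexes of free $S$-modules on the space of framed links in $\mathbb{R}^3$. Modulo $S_+$ and up to shift, its fibres compute Khovanov--Rozansky homology.
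\end{itemize}
\end{thm*}

We build $\cF_N$ in three steps. We extend the braiding of \cite{LMRSW} to singular Soergel bimodules. We then set to zero the strands with label greater than $N$. Finally we invert $D$.

The difficulty is in the second step. The quotient must be taken in the additive $2$-category, before complexes are formed. The induced functor on complexes is in general not a localization, and the braiding does not preserve the additive $2$-category, so no universal property evidently carries the braiding along. Theorem \ref{thm:descent} shows that it descends nevertheless, and uniquely. That theorem applies to any monoidal ideal.

Several ideas come from earlier work. Deducing coherence from the discreteness of mapping spaces is the method of \cite{LMRSW}, and earlier of \cite{CMW}. The use of $\Lambda^{N-a}$ as a dual is the tag calculus of \cite{CKM}. The completion at distinct eigenvalues in \S\ref{sec:quot} is in the spirit of \cite{RW}. The inversion of $D$ adapts a criterion of Voevodsky and Robalo \cite{Rob} to the braided case.

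The second item of the theorem is the hypothesis of the tangle hypothesis for framed surfaces in $\mathbb{R}^4$ \cite[\S4.4]{Lur}. We use only the case of dimension one, proved in \cite{AF}. We do not construct invariants of $4$-manifolds, nor the additional structure that an oriented theory would need. Our objects model tensor $2$-products on the Howe dual side, and we do not compare $\boxtimes$ with the operation of \cite{Mc1,Mc2}.

\subsection{Outline summary}
\begin{itemize}
\item \S\ref{sec:back} collects the results we quote and extends the braiding to singular Soergel bimodules.
\item \S\ref{sec:descent} proves the descent theorem.
\item \S\ref{sec:quot} studies the quotient by labels greater than $N$ and shows that it does not collapse.
\item \S\ref{sec:duals} inverts $D$ and constructs duals and adjoints.
\item \S\ref{sec:links} identifies the Hom categories and the link invariant.
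\end{itemize}

\section{Background: the braiding on Soergel bimodules}\label{sec:back}

\subsection{Conventions}\label{sec:conv}

Algebras and modules are graded, and $q$ is the grading shift. A \emph{shift} of $Y$ is an object $q^iY[j]$. We write $\Hom$ and $\End$ for graded spaces of morphisms.

Following \cite{LMRSW}, let $\add$ (resp.\ $\st$) be the $\infty$-category of small idempotent-complete additive (resp.\ stable) $k$-linear $\infty$-categories with an action of $\mathbb{Z}$. Both are presentably symmetric monoidal. The forgetful functor $\st\to\add$ has a symmetric monoidal left adjoint $\Kb$, and the unit $\cE\to\Kb\cE$ is fully faithful.

Call $\cE\in\add$ \emph{ordinary} if it is a $1$-category. Then $\Kb\cE$ is the $\infty$-category of bounded complexes. Because $k$ is a field, a tensor product of ordinary categories is ordinary: one tensors the graded morphism spaces and adjoins sums and summands. A functor is \emph{dominant} if every object of its target is a summand of an object in its image.

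Let $\Cat$ be the presentably symmetric monoidal $\infty$-category of $\st$-enriched $\infty$-categories \cite{GH}. A braided $2$-category is an $\EE_2$-algebra in $\Cat$. We keep the symbol $\otimes$ for the product of $\Cat$ itself.

For a set $X$, let $\Cat_X[\st]$ be the $\infty$-category of enriched categories with set of objects $X$ and of functors that fix $X$; these are the categorical algebras of \cite{GH}. Define $\Cat_X[\add]$ likewise. An object of $\Cat_X[\st]$ presents an object of $\Cat$ with the same Hom categories. We use three standard facts.
\begin{enumerate}[label=(C\arabic*),leftmargin=1.2cm]
\item Tensor products are computed by multiplying the sets of objects and tensoring the Hom categories.
\item Let $\cB\in\Cat_X[\st]$ and $\cC\in\Cat$, and let $g$ be a map from $X$ to the space of objects of $\cC$. The fibre of $\Map(\cB,\cC)$ over $g$ is the mapping space from $\cB$ to $g^*\cC$ in $\Cat_X[\st]$. Here $g^*\cC(x,y)=\cC(gx,gy)$.
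\item Filtered colimits are computed on objects and on Hom categories.
\end{enumerate}

A \emph{linear $2$-category} is an object $\cA$ of some $\Cat_X[\add]$ whose Hom categories are ordinary. This is a graded $k$-linear bicategory in the usual sense. Applying $\Kb$ to its Hom categories gives $\Kb\cA\in\Cat$.

\subsection{Soergel bimodules}

Let $R=R_d=k[x_1,\dots,x_d]$ with $\deg x_i=2$. Let $\SBim_d$ be the monoidal category of Soergel bimodules for the symmetric group $S_d$. Tensor product over $k$ gives $\boxtimes:\SBim_d\otimes\SBim_e\to\SBim_{d+e}$.

\begin{thm}[Thms.~A and B of \cite{LMRSW}]\label{thm:lmrsw}
There is a braided $2$-category $\cH$ with objects $d\geq0$, endomorphism categories $\cH_d=\Kb\SBim_d$, and no other nonzero Hom categories. Its product is addition on objects and $\boxtimes$ on complexes. The braiding of the object $1$ with itself is the Rouquier complex of a generator of the braid group.
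\end{thm}

Let $\ba$ be a finite sequence of integers $\geq0$ with sum $d$. Write $S_{\ba}\subset S_d$ for the Young subgroup and $R^{\ba}$ for its invariants. A \emph{singular Soergel bimodule} $\ba\to\bb$ is a summand of the restriction of a Soergel bimodule to an $(R^{\bb},R^{\ba})$-bimodule. These form a linear $2$-category $\cA$, with no nonzero $1$-morphisms between sequences of different sums. The product $\boxtimes$ concatenates sequences.

The bimodule $R^{(a,b)}$ gives a merge $m_{a,b}:(a,b)\to(a+b)$ and a split $s_{a,b}:(a+b)\to(a,b)$. The \emph{rungs} are, with the usual grading shifts,
\begin{align*}
E^{(c)}&=(m_{a,c}\boxtimes1)\circ(1\boxtimes s_{c,b-c}):(a,b)\to(a+c,b-c),\\
F^{(c)}&=(1\boxtimes m_{c,b})\circ(s_{a-c,c}\boxtimes1):(a,b)\to(a-c,b+c).
\end{align*}
Write $K(\cA)$ for the category of split Grothendieck groups of $\cA$, tensored with $\mathbb{Q}(q)$. Let $\Fund$ be the full subcategory of $U_q(\gl_N)$-modules on the $\Lambda^{\ba}V$. Call a sequence \emph{large} if it has a part greater than $N$. We need the following facts.

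\begin{enumerate}[label=(S\arabic*),leftmargin=1.2cm]
\item The Hom categories of $\cA$ are Krull--Schmidt, with morphism spaces that are bounded below and finite-dimensional in each degree. Every $1$-morphism has both adjoints. For $Y:\ba\to\bb$, the bimodule $R\otimes_{R^{\bb}}Y\otimes_{R^{\ba}}R$ is a Soergel bimodule \cite{Wil}.
\item On sequences with $s$ parts, the rungs define an action of the Kac--Moody $2$-category of $\Sl_s$, in which $E^{(c)}$ and $F^{(c)}$ are the divided powers \cite{KL}.
\item There is a full monoidal functor $K(\cA)\to\Fund$ with $\ba\mapsto\Lambda^{\ba}V$. Its kernel is spanned by the morphisms that factor through a large sequence. This is the identification of $K(\cA)$ with the Schur algebroid \cite{Wil}, combined with quantum skew Howe duality \cite[\S4]{CKM}.
\item Let $G$ be a product of symmetric groups, acting on a polynomial ring $Q$ by permuting its variables. Let $H\neq1$ be a standard parabolic subgroup. A tensor product of Soergel bimodules for $G$ with a factor $Q\otimes_{Q^H}Q$ has no shift of $Q$ as a summand.
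\end{enumerate}
For (S4), take the character of the Hecke algebra that kills the generating Soergel bimodules. It kills every indecomposable other than $Q$, so it counts the multiplicity of $Q$.

\subsection{Adding the singular objects}

\begin{prop}\label{prop:W}
The enriched category $\cW=\Kb\cA$ is a braided $2$-category whose product is $\Kb$ of $\boxtimes:\cA\otimes\cA\to\cA$. It contains $\cH$ as the full braided subcategory on the sequences $(1,\dots,1)$.
\end{prop}

\begin{proof}
An $\st$-enriched presheaf on $\cH$ is a family of right $\cH_d$-modules. Day convolution gives these presheaves an $\EE_2$-monoidal structure that extends the one on $\cH$ \cite{Hin}. The product of an $\cH_d$-module and an $\cH_e$-module is their tensor product, induced to $\cH_{d+e}$.

For $\ba$ with sum $d$, let $A_{\ba}=\End_{R^{\ba}}(R)$, a nil affine Hecke algebra. As an $R$-bimodule it is a shift of $R\otimes_{R^{\ba}}R$, so it is an algebra in $\SBim_d$. We have $A_{\ba}\boxtimes A_{\bb}=A_{\ba\bb}$ and $A_{(1,\dots,1)}=R$. Let $\cM_{\ba}$ be the right $\cH_d$-module of compact left $A_{\ba}$-modules in $\mathrm{Ind}\,\cH_d$.

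By \cite[\S\S4.8.4--4.8.5]{HA}, the product of $\cM_{\ba}$ and $\cM_{\bb}$ is $\cM_{\ba\bb}$. The module functors $\cM_{\ba}\to\cM_{\bb}$ are the $(A_{\bb},A_{\ba})$-bimodules that are compact as left modules. Composition is the relative tensor product, and the product of bimodules is $\boxtimes$. Thus the $\cM_{\ba}$ span a braided $2$-category containing $\cH$. It remains to compute its Hom categories.

Since $R$ is free over $R^{\ba}$, the algebras $A_{\ba}$ and $R^{\ba}$ are Morita equivalent. Under this equivalence the multiplication $A_{\ba}\otimes_RA_{\ba}\to A_{\ba}$ becomes evaluation at $1$, a map $\Hom_{R^{\ba}}(R,R^{\ba})\to R^{\ba}$. Averaging over $S_{\ba}$ splits this map. So $A_{\ba}$ is separable, and every bimodule $Y$ is a retract of the free bimodule $A_{\bb}YA_{\ba}$. Hence the Hom category is the thick subcategory generated by the free bimodules on Soergel bimodules.

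The complex of maps from the free bimodule on $B$ to the one on $B'$ is the complex of maps $B\to A_{\bb}B'A_{\ba}$ in $\cH_d$. It is concentrated in cohomological degree $0$. So the Hom category is $\Kb$ of the ordinary category of summands of these free bimodules. By separability, their relative tensor products are the underived ones. Finally, the Morita equivalence takes the free bimodule on $B$ to a shift of the restriction of $B$, and it respects composition and $\boxtimes$.
\end{proof}

\section{Descent of braidings}\label{sec:descent}

In this section $\cA$ is any linear $2$-category, with set of objects $X$.

\begin{defn}
Suppose that $\cC=\Kb\cA$ is given the structure of a braided $2$-category. We call $\cA$ a \emph{heart} of $\cC$ if the product $\cC\otimes\cC\to\cC$ is equivalent to $\Kb$ of a $2$-functor $\boxtimes:\cA\otimes\cA\to\cA$.

A \emph{monoidal ideal} $\cI$ of $\cA$ is a family of ideals in the categories $\cA(x,y)$, stable under $q^{\pm1}$. We require it to be stable under horizontal composition and under $\boxtimes$ with arbitrary $2$-morphisms, on either side. The linear $2$-category $\cA/\cI$ has the same objects as $\cA$. Its Hom categories are the idempotent completions of the $\cA(x,y)/\cI$.
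\end{defn}

The definition places no condition on the braiding. Its components may be arbitrary invertible complexes.

\begin{thm}\label{thm:descent}
Let $\cC$ be a braided $2$-category with heart $\cA$, and let $\cI$ be a monoidal ideal. Put $\bA=\cA/\cI$ and $\bC=\Kb\bA$. There is an $\EE_2$-structure on $\bC$ for which the projection $p:\cC\to\bC$ is an $\EE_2$-functor, and the space of such structures on $\bC$ and $p$ is contractible. The $2$-category $\bA$ is a heart of $\bC$.
\end{thm}

The proof has two parts. The first reduces descent to a condition on single operations.

\begin{lem}\label{lem:operad}
Let $B$ be an $\EE_n$-algebra in a symmetric monoidal $\infty$-category $\mathsf{V}$, and let $p:B\to\bar B$ be a morphism of $\mathsf{V}$. Suppose that for each $r\geq0$ and each operation $\mu:B^{\otimes r}\to B$ of the $\EE_n$-structure, the fibre of
\[
\Map(\bar B^{\otimes r},\bar B)\longrightarrow\Map(B^{\otimes r},\bar B)
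\]
over $p\mu$ is contractible. Then the space of $\EE_n$-structures on the arrow $p$ that extend the one on $B$ is contractible.
\end{lem}

\begin{proof}
Regard $p$ as an object of the symmetric monoidal category of arrows of $\mathsf{V}$. Taking the source gives a map of endomorphism operads $\mathcal{E}nd(p)\to\mathcal{E}nd(B)$. In arity $r$ it is the projection
\[
\Map(B^{\otimes r},B)\times_{\Map(B^{\otimes r},\bar B)}\Map(\bar B^{\otimes r},\bar B)\longrightarrow\Map(B^{\otimes r},B).
\]
Its fibre over $\mu$ is the space in the statement. So its pullback along $\EE_n\to\mathcal{E}nd(B)$ is a map of operads $\mathcal{O}\to\EE_n$ that is an equivalence in every arity. The space in question is the space of sections of this equivalence.
\end{proof}

The second part verifies that condition for operations that preserve the heart.

\begin{lem}\label{lem:extension}
Let $P:\cB\to\bB$ be a $2$-functor between linear $2$-categories with the same set of objects $Y$. Assume that $P$ fixes $Y$ and is full and dominant on Hom categories. Let $\Phi:\bB\to\cE$ be a $2$-functor to a linear $2$-category. Then the fibre of
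\[
\Map_{\Cat}(\Kb\bB,\Kb\cE)\longrightarrow\Map_{\Cat}(\Kb\cB,\Kb\cE)
\]
over $\Kb(\Phi P)$ is contractible.
\end{lem}

\begin{proof}
Both mapping spaces lie over the space of maps from $Y$ to the objects of $\Kb\cE$, and restriction along $P$ commutes with the two projections. Let $g$ be the map on objects given by $\Phi$. By (C2) and the adjunction for $\Kb$, we may compute the fibre in
\begin{equation}\label{eq:fibre}
\Map(\bB,g^*\Kb\cE)\longrightarrow\Map(\cB,g^*\Kb\cE),
\end{equation}
where the mapping spaces are now those of $\Cat_Y[\add]$.

On each Hom category, $g^*\cE\to g^*\Kb\cE$ is the inclusion of a full subcategory closed under summands. The forgetful functor from $\Cat_Y[\add]$ to families of Hom categories is conservative and preserves limits. Hence this inclusion is a monomorphism, and a morphism factors through it exactly when it does so on each Hom category.

A point of our fibre is a morphism from $\bB$ whose restriction to $\cB$ lands in $g^*\cE$. Since $P$ is dominant, the morphism itself lands in $g^*\cE$. So the fibre of \eqref{eq:fibre} is the fibre of
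\begin{equation}\label{eq:fibre2}
\Map(\bB,g^*\cE)\longrightarrow\Map(\cB,g^*\cE)
\end{equation}
over $\Phi P$.

All Hom categories in \eqref{eq:fibre2} are ordinary, so both sides are groupoids. Their objects are the linear pseudofunctors that fix $Y$. Their morphisms are the families of natural isomorphisms, one for each Hom category, that are compatible with composition and units. A natural isomorphism extends uniquely along a full and dominant functor. The compatibilities may be checked on the $1$-morphisms in the image of $P$. So \eqref{eq:fibre2} is fully faithful, and its fibres are empty or contractible. The fibre over $\Phi P$ contains $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:descent}]
We check the hypothesis of Lemma \ref{lem:operad} with $\mathsf{V}=\Cat$. For $r=0$ there is nothing to check, so let $r\geq1$. The condition depends only on the homotopy class of $\mu$, and the space $\EE_2(r)$ is connected. We may therefore assume that $\mu$ is $\Kb$ of the iterated product $\boxtimes_r:\cA^{\otimes r}\to\cA$.

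The projection $P:\cA^{\otimes r}\to\bA^{\otimes r}$ is full and dominant on Hom categories. Its kernel is generated by the tensors with at least one factor in $\cI$. Since $\cI$ is a monoidal ideal, the composite $\cA^{\otimes r}\to\cA\to\bA$ kills these tensors. It therefore has the form $\Phi P$ for a $2$-functor $\Phi:\bA^{\otimes r}\to\bA$.

By (C1) and the monoidality of $\Kb$, we have $p^{\otimes r}=\Kb P$ and $p\mu=\Kb(\Phi P)$. Lemma \ref{lem:extension} shows that the required fibre is contractible, and Lemma \ref{lem:operad} gives the $\EE_2$-structure. For $r=2$ the fibre contains $\Kb\Phi$. This is therefore the product of $\bC$, and $\bA$ is a heart.
\end{proof}

\begin{rem}
The braiding is a path in $\EE_2(2)$, and along it the heart is not preserved. This does no harm. A map of spaces with a contractible fibre over one point is an equivalence over the whole component of that point.
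\end{rem}

\section{Labels greater than $N$}\label{sec:quot}

From now on $\cA$ is again the $2$-category of singular Soergel bimodules. Let $\cI$ consist of the $2$-morphisms that factor through a finite sum of composites $Y'\circ Y''$ whose middle object is large. This is a monoidal ideal, because a concatenation involving a large sequence is large. Put
\[
\bA=\cA/\cI,\qquad \bW=\Kb\bA.
\]
By Proposition \ref{prop:W} and Theorem \ref{thm:descent}, $\bW$ is a braided $2$-category and $\cW\to\bW$ is braided. The large sequences become zero objects.

The Hom categories of $\bA$ are Krull--Schmidt. Their indecomposables are the indecomposables of $\cA$ that remain nonzero, and these give a basis of the Grothendieck group. In particular, two $1$-morphisms with the same class in $K(\bA)$ are isomorphic.

Write $D=(N)$ and $D^r=(N,\dots,N)$. In $\cA$ the endomorphism ring of $1_{D^r}$ is $R^{D^r}=S^{\otimes r}$. Let $\Gamma_r$ be its quotient by $\cI$, which is the endomorphism ring of $1_{D^r}$ in $\bA$.

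\subsection{The quotient does not collapse}

\begin{lem}\label{lem:collapse}
For $r\geq1$, the multiplication map $S^{\otimes r}\to S$ factors through $\Gamma_r$.
\end{lem}

\begin{proof}
Let $f\in S^{\otimes r}$ lie in $\cI$. Let $\mathbf{z}\in k^N$ have distinct coordinates, and put $d=rN$ and $\mathbf{p}=(\mathbf{z},\dots,\mathbf{z})\in k^d$. Such $\mathbf{z}$ are Zariski dense, so it suffices to prove that $f(\mathbf{p})=0$.

Complete at the maximal ideal of $R^{S_d}$ defined by the orbit $O=S_d\,\mathbf{p}$. Then $R$ becomes $\prod_{\bx\in O}\hat R_{\bx}$. A Soergel bimodule $B$ becomes a matrix of components ${}_{\bx}B_{\by}$, and tensor product becomes matrix multiplication.

Let $Q=k[t_{jl}]$, with $1\leq j\leq N$ and $1\leq l\leq r$, and let $\hat Q$ be its completion at the origin. The group $G=(S_r)^N$ acts on $Q$. Identify each $\hat R_{\bx}$ with $\hat Q$ by setting $t_{jl}=x_i-z_j$, where $i$ is the position of the $l$-th occurrence of $z_j$ in $\bx$.

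Let $\bc$ be a sequence with sum $d$. The $(\bx,\by)$ component of $R\otimes_{R^{\bc}}R$ is zero unless $\by\in S_{\bc}\,\bx$. In that case each block of $\bc$ contains the same occurrences $(j,l)$ for $\bx$ as for $\by$, and
\begin{equation}\label{eq:component}
{}_{\bx}(R\otimes_{R^{\bc}}R)_{\by}=\hat Q\otimes_{\hat Q^H}\hat Q.
\end{equation}
Here $H\subset G$ is the standard parabolic subgroup that permutes the occurrences of each $z_j$ within each block. If $\bc$ is large, some block contains some $z_j$ twice, so $H\neq1$.

Formula \eqref{eq:component} applies to the generators of $\SBim_d$. Hence every component of a Soergel bimodule is a summand of a completed Soergel bimodule for $G$. Now let $\bc$ be large, and let $B'$ and $B''$ be Soergel bimodules. By \eqref{eq:component} and (S4), each component of
\[
B'\otimes_{R^{\bc}}B''=B'\otimes_R(R\otimes_{R^{\bc}}R)\otimes_RB''
\]
is a summand of the completion $\hat Z$ of a Soergel bimodule $Z$ for $G$ that has no shift of $Q$ as a summand. A composite $Q\to Z\to Q$ of homogeneous maps is then never a nonzero scalar. Since $\Hom$ commutes with completion, every composite $\hat Q\to\hat Z\to\hat Q$ lies in the maximal ideal of $\hat Q$.

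We may assume that $f$ is a single composite $1_{D^r}\to Y'\otimes_{R^{\bc}}Y''\to1_{D^r}$ with $\bc$ large. Tensor it on both sides with $R$ over $R^{D^r}$. By (S1), and because $R^{\bc}$ is a summand of $R$, the middle term becomes a summand of a bimodule $B'\otimes_{R^{\bc}}B''$ as above. The outer terms become $R\otimes_{R^{D^r}}R$. Its $(\mathbf{p},\mathbf{p})$ component is $\hat Q$ by \eqref{eq:component}, since $H=1$ in this case. So $f$ lies in the maximal ideal of $\hat R_{\mathbf{p}}$.
\end{proof}

\subsection{Grothendieck groups and the determinant}

\begin{prop}\label{prop:K0}
The monoidal categories $K(\bA)$ and $\Fund$ are equivalent, with $\ba$ corresponding to $\Lambda^{\ba}V$.
\end{prop}

\begin{proof}
By (S3), the projection $K(\cA)\to K(\bA)$ induces a full monoidal functor $\Fund\to K(\bA)$. Suppose that its kernel is nonzero. By semisimplicity the kernel contains the projector $e$ onto a simple summand $L$ of some $\Lambda^{\ba}V$.

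For large $r$ the module $\det^r\otimes L^*$ is polynomial, so it is a summand of some $\Lambda^{\bc}V$. Then $\det^r$ is a summand of $\Lambda^{\bc}V\otimes L$, and its identity factors through $1\otimes e$. So $1_{D^r}=0$ in $\bA$. This contradicts Lemma \ref{lem:collapse}.
\end{proof}

\begin{lem}\label{lem:simple}
Suppose that $\Lambda^{\ba}V$ is simple. Then $\bA(\ba,\ba)$ is the category of finitely generated graded free modules over $\Gamma=\End(1_{\ba})$. Every invertible $1$-morphism in $\bW(\ba,\ba)$ is a shift of $1_{\ba}$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:K0} there is exactly one indecomposable up to shift. The ring $\Gamma$ is a nonzero graded quotient of $R^{\ba}$, so $1_{\ba}$ is that indecomposable. Composition of $1$-morphisms is then $\otimes_\Gamma$. An invertible complex remains invertible after applying $-\otimes_\Gamma k$, so its minimal model has total rank one.
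\end{proof}

In particular the braiding $\beta_{D,D}$ is a shift of $1_{D^2}$.

\begin{prop}\label{prop:Gamma}
For $r\geq1$ we have $\Gamma_r=S$ and $\bA(D^r,D^r)=S\proj$. The functor $D\boxtimes-:\bA(D^r,D^r)\to\bA(D^{r+1},D^{r+1})$ is an equivalence.
\end{prop}

\begin{proof}
Let $f\in S=\End(1_D)$. By naturality of the braiding, the endomorphisms of $\beta_{D,D}$ induced by $f\boxtimes1$ on its source and by $1\boxtimes f$ on its target are conjugate. Since $\beta_{D,D}$ is a shift of the identity and $\Gamma_2$ is commutative, this gives $f\boxtimes1=1\boxtimes f$ in $\Gamma_2$.

It follows that all $r$ copies of $S$ have the same image in $\Gamma_r$, element by element. Together with Lemma \ref{lem:collapse} this gives $\Gamma_r=S$, compatibly with $D\boxtimes-$. The remaining claims follow from Lemma \ref{lem:simple}.
\end{proof}

\begin{lem}\label{lem:rungs}
For $0\leq a\leq N$, the rungs $E^{(N-a)}:(a,N)\to(N,a)$ and $F^{(N-a)}:(N,a)\to(a,N)$ are mutually inverse in $\bA$.
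\end{lem}

\begin{proof}
Put $b=N-a$. By (S2), in the Grothendieck group we have
\[
F^{(b)}E^{(b)}1_{(a,N)}=\sum_{j=0}^{b}\begin{bmatrix}b\\ j\end{bmatrix}E^{(j)}F^{(j)}1_{(a,N)}.
\]
For $j>0$ the rung $F^{(j)}1_{(a,N)}$ vanishes in $\bA$, because it produces the label $N+j$. So $F^{(b)}E^{(b)}$ has the class of the identity, and is isomorphic to it. The other composite is treated in the same way.
\end{proof}

\section{Duals}\label{sec:duals}

\subsection{Inverting an object}

\begin{prop}\label{prop:tel}
Let $\cB$ be a braided $2$-category, and let $D$ be an object such that $\beta_{D,D}$ is a shift of the identity. Put $t=D\boxtimes-$, and let
\[
T=\colim\bigl(\cB\xrightarrow{\ t\ }\cB\xrightarrow{\ t\ }\cdots\bigr).
\]
Then $T$ is a braided $2$-category, the functor $\cB\to T$ from the first term is braided, and $D$ is invertible in $T$. An object $x$ of the $r$-th term, counted from $0$, becomes $D^{-r}\boxtimes x$.
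\end{prop}

\begin{proof}
The functor $t$ is a morphism of right $\cB$-modules in $\Cat$, so $T$ is a right $\cB$-module.

\emph{Step 1: $D$ acts on $T$ by an equivalence.} The action is induced by the map of telescopes whose components are $\rho=-\boxtimes D$ and whose squares are filled by the associator. Use the braiding $\beta_{-,D}:\rho\simeq t$ to replace each component by $t$. Each square is then filled by an automorphism of $t^2$. The hexagon identity
\[
\beta_{D\boxtimes x,D}\simeq(\beta_{D,D}\boxtimes x)\circ(D\boxtimes\beta_{x,D}),
\]
which is natural in $x$, shows that this automorphism is $\beta_{D,D}^{\pm1}\boxtimes-$. By hypothesis it is a shift $\sigma$.

A shift is a natural automorphism of every functor in $\Cat$, compatibly with composition on both sides. So we may twist the $r$-th identification $\rho\simeq t$ by $\sigma^{\pm r}$, after which every square is filled by the identity. A map of telescopes is determined by its components and its squares. Our map is therefore equivalent to the one that moves each term one step forward, and that map induces an equivalence on the colimit.

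\emph{Step 2: $T$ is a localization of $\cB$.} Let $\cM$ be the category of right $\cB$-modules in $\Cat$. Let $L:\cM\to\mathcal{L}$ be its localization at the maps $K\otimes t$, for $K\in\Cat$. Maps from $K\otimes\cB$ to a module $M$ are the same as functors $K\to M$, and $t$ induces on them the action of $D$. So $M$ is local exactly when $D$ acts on it by an equivalence. The map $\cB\to T$ is an $L$-equivalence, and $T$ is local by Step 1. Hence $T=L\cB$.

\emph{Step 3: the $\EE_2$-structure.} The functor that sends an algebra in $\Cat$ to its category of right modules, pointed by the free module, is symmetric monoidal and fully faithful. Its right adjoint takes the endomorphisms of the marked object \cite[Thms.~4.8.5.11 and 4.8.5.16]{HA}. By additivity \cite[Thm.~5.1.2.2]{HA}, $\cM$ is therefore an $\EE_1$-algebra in $\Cat$-linear presentable $\infty$-categories, with unit $\cB$.

The category $\cM$ is generated under colimits by the objects $K'\otimes\cB$. The product of $K\otimes t$ with such an object, on either side, is $(K\otimes K')\otimes t$. So the $L$-equivalences are stable under the product of $\cM$. Tensor powers of $L$ are again localizations, so Lemma \ref{lem:operad} applies and makes $L$ a morphism of $\EE_1$-algebras.

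The right adjoint above is lax symmetric monoidal. Applied to $L$, it gives a morphism of $\EE_2$-algebras
\[
\cB=\underline{\End}_{\cM}(\cB)\longrightarrow\underline{\End}_{\mathcal{L}}(L\cB)=\underline{\Hom}_{\cM}(\cB,L\cB)=T.
\]
It induces the given right $\cB$-module structure on $T$. By Step 1, $-\boxtimes D$ is an equivalence of $T$, so $D$ is invertible.

Finally, let $u_r$ be the unit object of the $r$-th term. The object $x$ of that term is $u_r\boxtimes x$. Taking $x=D^r$ gives $u_r\boxtimes D^r\simeq\one$, so $u_r\simeq D^{-r}$.
\end{proof}

\begin{defn}
Let $\cF_N$ be the braided $2$-category obtained by applying Proposition \ref{prop:tel} to $\bW$ and $D=(N)$. Let $\Lambda^a$ be the image of the sequence $(a)$.
\end{defn}

The hypothesis on $\beta_{D,D}$ holds by Lemma \ref{lem:simple}. We have braided functors $\cH\to\cW\to\bW\to\cF_N$, and by (C3),
\begin{equation}\label{eq:homs}
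\cF_N(\Lambda^{\ba},\Lambda^{\bb})=\colim_r\,\Kb\bA(D^r\ba,D^r\bb).
\end{equation}
This proves the first item of the main result.

The functor $\det\otimes-$ is fully faithful on $\Fund$. So by Proposition \ref{prop:K0}, the transition maps in \eqref{eq:homs} are bijective on Grothendieck groups tensored with $\mathbb{Q}(q)$. This proves the third item. Proposition \ref{prop:Gamma} gives $\cF_N(\one,\one)=\Kb(S\proj)$.

\subsection{Duals and adjoints}

\begin{prop}\label{prop:duals}
Let $a,b\geq0$ with $a+b=N$. Then
\[
m_{a,b}\boxtimes D^{-1}:\Lambda^a\boxtimes(\Lambda^b\boxtimes D^{-1})\to\one
\]
is the evaluation of a duality, and
\[
s_{a,b}\boxtimes D^{-1}:\one\to\Lambda^a\boxtimes(\Lambda^b\boxtimes D^{-1})
\]
is the coevaluation of a duality. Every object of $\cF_N$ has a dual.
\end{prop}

\begin{proof}
Duality can be checked in the monoidal category of isomorphism classes of $1$-morphisms. We write $[P,Q]$ for its sets of morphisms and omit $\boxtimes$. Put $U=\Lambda^a$ and $U'=\Lambda^b$. Put $m=m_{a,b}:UU'\to D$ and $s=s_{b,a}:D\to U'U$. Up to shift, the composites
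\[
z=(mU)\circ(Us):UD\to DU,\qquad z'=(U'm)\circ(sU'):DU'\to U'D
\]
are the rungs $E^{(b)}$ and $F^{(a)}$. They are invertible by Lemma \ref{lem:rungs}.

For any objects $P$ and $Q$, consider
\[
[P,U'Q]\xrightarrow{\ \alpha\ }[UP,DQ]\xrightarrow{\ \gamma\ }[DP,U'DQ]\xrightarrow{\ \alpha\ }[UDP,DDQ].
\]
Here $\alpha$ tensors with $U$ on the left and then composes with $m$. The map $\gamma$ tensors with $U'$ on the left and then precomposes with $s$. The interchange law gives
\[
\gamma\alpha(f)=(z'Q)\circ(Df),\qquad \alpha\gamma(g)=(Dg)\circ(zP).
\]
Both composites are bijections, since $z$, $z'$ and $D$ are invertible. Hence $\alpha$ and $\gamma$ are bijections.

The bijectivity of $\alpha$ for all $P$ and $Q$ says that $D^{-1}m$ is an evaluation. The bijectivity of $\gamma$ says that $sD^{-1}$ is a coevaluation. The hypotheses on $z$ and $z'$ are unchanged when the order of tensor factors is reversed, so $mD^{-1}$ is an evaluation too. Exchanging $a$ and $b$ gives the stated coevaluation.

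Zero objects and invertible objects have duals, and duals are inherited by products. So every object has a dual.
\end{proof}

\begin{prop}\label{prop:adjoints}
Every $1$-morphism of $\cF_N$ has a left and a right adjoint.
\end{prop}

\begin{proof}
By (S1) this holds in $\cA$. It holds in $\bA$ because $2$-functors preserve adjunctions and every $1$-morphism of $\bA$ comes from $\cA$. It holds in $\bW$ because the adjoint of a bounded complex is the transposed complex of adjoints. By \eqref{eq:homs}, every $1$-morphism of $\cF_N$ is, up to equivalences of its source and target, of the form $D^{-r}\boxtimes Y$ with $Y$ in $\bW$.
\end{proof}

These two propositions prove the second item of the main result.

\section{Hom categories and links}\label{sec:links}

\subsection{Hom categories}

For objects $x$ and $y$ of $\cF_N$, duality gives $\cF_N(x,y)\simeq\cF_N(\one,y\boxtimes x^*)$. We can write $y\boxtimes x^*\simeq D^{-n}\boxtimes\Lambda^{\ba}$ with $n\geq1$. So every Hom category is equivalent to some $\cF_N(D^n,\Lambda^{\ba})$, and this is zero unless $\ba$ has sum $nN$. The next proposition therefore completes the fourth item of the main result.

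We use the uniqueness theorem for simple $2$-representations \cite[\S5.1]{Rou1}, \cite[\S4]{Rou2}, \cite{KK}. Consider a graded, additive, idempotent-complete, integrable $2$-representation. Suppose it is generated by an object $v$ of weight $\lambda$ with $\End(v)=k$ and $E_iv=0$ for all $i$. Then it is equivalent to the $2$-representation $\mathcal{L}(\lambda)$ on finitely generated graded projective modules over the cyclotomic quiver Hecke algebras of highest weight $\lambda$.

Fix $s>n\geq1$. We identify $D^n$ with the sequence $(N,\dots,N,0,\dots,0)$ of length $s$. Put $\mathcal{K}=\bigoplus_{\ba}\bA(D^n,\ba)$, where $\ba$ runs over the sequences with $s$ parts and sum $nN$. By (S2), composition with rungs makes $\mathcal{K}$ a $2$-representation of $\Sl_s$. The ring $S=\End(1_{D^n})$ acts on $\mathcal{K}$ from the side of the source, and this commutes with the rungs.

\begin{prop}\label{prop:homs}
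The functor $\Kb\bA(D^n,\ba)\to\cF_N(D^n,\Lambda^{\ba})$ is an equivalence. The morphism spaces of $\mathcal{K}$ are free of finite rank over $S$. The $2$-representation $\mathcal{K}/S_+$ is equivalent to $\mathcal{L}(N\omega_n)$.
\end{prop}

\begin{proof}
Let $Y,Y':D^n\to\ba$ be $1$-morphisms of $\bA$, and let $Y^R$ be the right adjoint of $Y$. Then
\begin{equation}\label{eq:adj}
\Hom(Y,Y')\cong\Hom(1_{D^n},Y^R\circ Y').
\end{equation}
By Proposition \ref{prop:Gamma}, $Y^R\circ Y'$ is a finite sum of grading shifts of $1_{D^n}$. So \eqref{eq:adj} is free of finite rank over $S$.

The $2$-functor $D\boxtimes-$ preserves adjoints and is an equivalence on $\bA(D^n,D^n)$. By \eqref{eq:adj} it is fully faithful on $\bA(D^n,\ba)$. Its source and target have the same number of indecomposables up to shift, by Proposition \ref{prop:K0}, so it is an equivalence. The same argument applies at every stage of \eqref{eq:homs}. This proves the first claim.

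The object $v=1_{D^n}$ of $\mathcal{K}$ is killed by every $E_i$, since applying $E_i$ would produce a label $N+1$ or $-1$. Its endomorphism ring in $\mathcal{K}/S_+$ is $k$. By Proposition \ref{prop:K0} and skew Howe duality,
\[
K_0(\mathcal{K})\otimes\mathbb{Q}(q)=\bigoplus_{\ba}\Hom_{U_q(\gl_N)}\bigl({\det}^n,\Lambda^{\ba}V\bigr)
\]
is the simple $U_q(\Sl_s)$-module of highest weight $N\omega_n$. It is generated by $[v]$. Hence every indecomposable of $\mathcal{K}$ is a summand of a shift of a monomial in the $F_i$ applied to $v$. The uniqueness theorem now applies.
\end{proof}

\subsection{The space of links}

Following \cite{AF}, a \emph{framing} of a link in $\mathbb{R}^3$ is a null-homotopy of its Gauss map to $\mathbb{RP}^2$. A framing orients the link, and every oriented link has one. We quote two results.
\begin{itemize}
\item Ayala and Francis \cite{AF} prove that the $\infty$-category of framed tangles in $\mathbb{R}^2\times[0,1]$ is the free rigid $\EE_2$-monoidal $\infty$-category on one object. The endomorphisms of its unit form the space $\mathrm{Links}$ of framed links.
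\item Let $L$ be the closure of a braid on $n$ strands. Write it as a ladder with $2n$ uprights. Upward strands have label $1$ and downward strands have label $N-1$. Cups and caps are splits and merges of the label $N$. The labels $0$ and $N$ are moved past other strands by invertible rungs, and crossings are Rouquier complexes. Apply this ladder to the highest weight object of the $2$-representation $\mathcal{L}(N\omega_n)$ of $\Sl_{2n}$. The resulting complex computes the $\Sl_N$ homology of $L$ defined in \cite{KR}, up to a shift and the usual choice of mirror convention \cite{Cau,LQR,QR,MW}.
\end{itemize}

The following theorem is the last item of the main result.

\begin{thm}\label{thm:links}
The object $\Lambda^1$ determines a map of spaces
\[
Z:\mathrm{Links}\longrightarrow\Kb(S\proj)^{\simeq}.
\]
For every framed link $L$, the complex $Z(L)\otimes_Sk$ computes the Khovanov--Rozansky homology of $L$ up to shift.
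\end{thm}

\begin{proof}
Discard the non-invertible $2$-morphisms of $\cF_N$. By Proposition \ref{prop:duals}, what remains is a rigid $\EE_2$-monoidal $\infty$-category. So $\Lambda^1$ determines an $\EE_2$-functor from framed tangles. Let $Z$ be its effect on the endomorphisms of the unit.

Present $L$ as the closure of a braid on $n$ strands, with Rouquier complex $T$. Then $Z(L)$ is the composite of $n$ nested coevaluations, the $1$-morphism $T\boxtimes1$, and $n$ nested evaluations. Depending on the framing, automorphisms of $\Lambda^1$ may be inserted along the strands.

Every automorphism of $\Lambda^1$ is a shift. Indeed, by \eqref{eq:homs} it comes from an invertible $1$-morphism of $\bW(D^r(1),D^r(1))$ for some $r$, and Lemma \ref{lem:simple} applies because $\det^r\otimes V$ is simple.

By uniqueness of duals, we may identify the image of a downward strand with $\Lambda^{N-1}\boxtimes D^{-1}$ in such a way that the coevaluation is $s_{1,N-1}\boxtimes D^{-1}$. By Proposition \ref{prop:duals}, the evaluation then differs from $m_{1,N-1}\boxtimes D^{-1}$ by an automorphism of $\Lambda^1$, and so by a shift.

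Now tensor with $D^n$ on the right. Use the invertible rungs of Lemma \ref{lem:rungs} to move the copies of $D$ past the downward strands and cancel the factors $D^{-1}$. This identifies $Z(L)\boxtimes D^n$, up to shift, with the ladder described above, evaluated in $\Kb\bA(D^n,D^n)$. By Proposition \ref{prop:homs} with $s=2n$, its reduction modulo $S_+$ is that ladder applied to the highest weight object of $\mathcal{L}(N\omega_n)$. The second quoted result finishes the proof.
\end{proof}

In particular, the algebra of chains on the loop space of $\mathrm{Links}$ at $L$ acts on the Khovanov--Rozansky complex of $L$. For $j\geq1$, a class in $\pi_{j+1}(\mathrm{Links},L)$ gives an endomorphism of that complex of cohomological degree $-j$, well defined up to homotopy.

\begin{thebibliography}{LMRSW}

\bibitem[Ag]{Ag} M. Aganagic, \emph{Knot categorification from mirror symmetry, Part III: string theory origin}, arXiv:2611.38377.

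\bibitem[AF]{AF} D. Ayala and J. Francis, \emph{The tangle hypothesis: dimension 1}, arXiv:2410.23965.

\bibitem[Cau]{Cau} S. Cautis, \emph{Clasp technology to knot homology via the affine Grassmannian}, Math. Ann. 363 (2015).

\bibitem[CKM]{CKM} S. Cautis, J. Kamnitzer and S. Morrison, \emph{Webs and quantum skew Howe duality}, Math. Ann. 360 (2014).

\bibitem[CMW]{CMW} D. Clark, S. Morrison and K. Walker, \emph{Fixing the functoriality of Khovanov homology}, Geom. Topol. 13 (2009).

\bibitem[CF]{CF} L. Crane and I. Frenkel, \emph{Four-dimensional topological quantum field theory, Hopf categories, and the canonical bases}, J. Math. Phys. 35 (1994).

\bibitem[GH]{GH} D. Gepner and R. Haugseng, \emph{Enriched $\infty$-categories via non-symmetric $\infty$-operads}, Adv. Math. 279 (2015).

\bibitem[Hin]{Hin} V. Hinich, \emph{Colimits in enriched $\infty$-categories and Day convolution}, Theory Appl. Categ. 39 (2023).

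\bibitem[KK]{KK} S.-J. Kang and M. Kashiwara, \emph{Categorification of highest weight modules via Khovanov--Lauda--Rouquier algebras}, Invent. Math. 190 (2012).

\bibitem[KL]{KL} M. Khovanov and A. Lauda, \emph{A categorification of quantum $\mathfrak{sl}(n)$}, Quantum Topol. 1 (2010).

\bibitem[KR]{KR} M. Khovanov and L. Rozansky, \emph{Matrix factorizations and link homology}, Fund. Math. 199 (2008).

\bibitem[LQR]{LQR} A. Lauda, H. Queffelec and D. Rose, \emph{Khovanov homology is a skew Howe $2$-representation of categorified quantum $\mathfrak{sl}_m$}, Algebr. Geom. Topol. 15 (2015).

\bibitem[LMRSW]{LMRSW} Y. L. Liu, A. Mazel-Gee, D. Reutter, C. Stroppel and P. Wedrich, \emph{A braided monoidal $(\infty,2)$-category of Soergel bimodules}, arXiv:2401.02956.

\bibitem[Lur]{Lur} J. Lurie, \emph{On the classification of topological field theories}, Current Developments in Mathematics 2008, International Press, 2009.

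\bibitem[HA]{HA} J. Lurie, \emph{Higher Algebra}, 2017.

\bibitem[MW]{MW} M. Mackaay and B. Webster, \emph{Categorified skew Howe duality and comparison of knot homologies}, Adv. Math. 330 (2018).

\bibitem[MR]{MR} A. Manion and R. Rouquier, \emph{Higher representations and cornered Heegaard Floer homology}, arXiv:2009.09627.

\bibitem[Mc1]{Mc1} M. McMillan, \emph{A tensor $2$-product of $2$-representations of $\mathfrak{sl}_2^+$}, preprint, 2022.

\bibitem[Mc2]{Mc2} M. McMillan, \emph{Tensor $2$-product for $\mathfrak{sl}_2$: extensions to the negative half}, J. Algebra 651 (2024), 119--186.

\bibitem[MT]{MT} V. Miemietz and F. Torzewska, \emph{Tensor products of $2$-representations}, arXiv:2610.38460.

\bibitem[MWW]{MWW} S. Morrison, K. Walker and P. Wedrich, \emph{Invariants of $4$-manifolds from Khovanov--Rozansky link homology}, Geom. Topol. 26 (2022).

\bibitem[QR]{QR} H. Queffelec and D. Rose, \emph{The $\mathfrak{sl}_n$ foam $2$-category: a combinatorial formulation of Khovanov--Rozansky homology via categorical skew Howe duality}, Adv. Math. 302 (2016).

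\bibitem[Rob]{Rob} M. Robalo, \emph{$K$-theory and the bridge from motives to noncommutative motives}, Adv. Math. 269 (2015).

\bibitem[RW]{RW} D. Rose and P. Wedrich, \emph{Deformations of colored $\mathfrak{sl}_N$ link homologies via foams}, Geom. Topol. 20 (2016).

\bibitem[Rou1]{Rou1} R. Rouquier, \emph{$2$-Kac--Moody algebras}, arXiv:0812.5023.

\bibitem[Rou2]{Rou2} R. Rouquier, \emph{Quiver Hecke algebras and $2$-Lie algebras}, Algebra Colloq. 19 (2012).

\bibitem[St]{St} C. Stroppel, \emph{Categorification: tangle invariants and TQFTs}, Proc. Int. Cong. Math. 2022, Vol. 2, 1312--1353.

\bibitem[SW]{SW} C. Stroppel and P. Wedrich, \emph{Braiding on type A Soergel bimodules: semistrictness and naturality}, arXiv:2412.20587.

\bibitem[Web]{Web} B. Webster, \emph{Knot invariants and higher representation theory}, Mem. Amer. Math. Soc. 250 (2017).

\bibitem[Wil]{Wil} G. Williamson, \emph{Singular Soergel bimodules}, Int. Math. Res. Not. (2011).

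\end{thebibliography}
\end{document}
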